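\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{problem}{Orbit problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\rmap}{\longrightarrow}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
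\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{The orbit problem for singular foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the leaves of a singular foliation need not be the orbits of a Lie groupoid or of a Lie algebroid, even locally, and even if one is free to change the module of vector fields that defines them. There is a counterexample generated by polynomial vector fields. The obstruction comes from deformation cohomology. Around a suitable leaf, Morita invariance, a Moser argument and a vanishing result over compact tori force every Lie algebroid to have an infinitesimal symmetry that the partition into leaves does not allow.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The orbits of a connected Lie group, the symplectic leaves of a Poisson manifold and the leaves of an ordinary foliation are instances of one construction. Each is the partition of a manifold into the orbits of a Lie algebroid (and, in the integrable case, of a Lie groupoid). Such a partition always comes from a singular foliation. Our purpose is to show that the converse fails, and to explain the failure by means of deformation cohomology.

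By a singular foliation on $M$ we mean, as in \cite{AS}, a locally finitely generated module $\F$ of vector fields which is closed under the bracket. Its values at $p$ form a subspace $F_p\subset T_pM$, and these are the tangent spaces of a partition of $M$ into leaves \cite{He}.

\begin{problem}
Does every point of $M$ have a neighbourhood carrying a Lie algebroid $A$, of finite rank, whose orbits are the leaves? That is, can one achieve $\rho(A_p)=F_p$ for all $p$ in the neighbourhood?
\end{problem}

The relation between Lie groupoids and singular foliations, the latter regarded as partitions, is the subject of Pradines' survey \cite{Pr}. Androulidakis and Zambon \cite{AZ} call the existence of a Lie algebroid an old question, and treat a different version of it, in which one asks for the equality of modules $\rho(\Gamma(A))=\F$. They note that this can fail globally, when the number of generators is unbounded. Later work has also concentrated on modules (see \cite[\S 3.1]{LLR}). Laurent-Gengoux, Lavau and Strobl \cite{LLS} proved that the vector fields on $\C^4$ preserving $z_1^3+\dots+z_4^3$ are not the image of a Lie algebroid of \emph{minimal} rank. Davis, Hung, Ko and Qi \cite{DHKQ} recently constructed Lie algebroids for the vector fields vanishing to a given order at a point.

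The orbit problem leaves much more freedom, as the following elementary fact shows.

\begin{prop}[Flexibility]\label{prop-flex}
Let $\F$ be a singular foliation on an open subset of $\R^m$. If all the leaves that are not points have the same dimension, then the leaves of $\F$ are the orbits of a Lie algebroid of rank $m$.
\end{prop}

This covers the examples of \cite{AZ}, \cite{LLS} and \cite{DHKQ} just mentioned. The proof multiplies everything by a function that is flat at the fixed points, which erases the invariants of the module there. An obstruction to the orbit problem must therefore be read off from the leaves alone, and we know of no earlier one. Our main result is:

\begin{thm}[Polynomial counterexample]\label{thm-poly}
For some $N$, there is a singular foliation on $\C^N=\R^{2N}$, generated by finitely many holomorphic polynomial vector fields, whose leaves are not the orbits of a smooth Lie algebroid on any neighbourhood of the origin.
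\end{thm}

The theorem excludes Lie algebroids of every finite rank. It also excludes real analytic and holomorphic ones, and Lie groupoids, whether local or global, Hausdorff or not. In terms of modules, it says that \emph{no} module with these leaves is locally the image of an anchor.

What the leaves do remember is holonomy, and the heart of the matter is a phenomenon around a single leaf.

\begin{thm}[Around a compact leaf]\label{thm-leaf}
There is a real analytic singular foliation on a $12$-dimensional manifold, with a compact leaf $L$, such that no Lie algebroid defined near $L$ has $L$ as an orbit and all its orbits contained in leaves. Near each point of $L$, the foliation is generated by commuting vector fields.
\end{thm}

Both results come from a restriction on the representations of Lie algebroids over flat vector bundles. Let $L$ be a connected manifold with base point $x$ and fundamental group $\Gamma$. Let $V\to L$ be a flat real vector bundle of rank $n$, and let $\alpha\in\Omega^1(L;V^*\otimes\C)$ be closed. Writing $t$ for a point of $V$, we obtain a $1$-form $\theta=\langle t,\alpha\rangle$ on the total space of $V$, which is closed along the horizontal leaves.

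\begin{dfn}\label{dfn-adm}
The triple $(L,V,\alpha)$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $n\geq 3$, and the Zariski closure of the image of $\Gamma$ in $GL(V_x\otimes \C)$ is transitive on the non-zero vectors;
\item[(A2)] there is a smooth map $j:(\T,0)\to (L,x)$ from a compact torus such that $\Lambda:=j_*\pi_1(\T)$ is normal in $\Gamma$ and acts trivially on $V_x$, and $j^*\alpha$ is not exact.
\end{enumerate}
\end{dfn}

\begin{thm}[Separation of weights]\label{thm-weights}
Let $(L,V,\alpha)$ be admissible. Let $B$ be a Lie algebroid over a neighbourhood of the zero section of $V$, whose anchor has the horizontal distribution as its image. Let $E$ be a representation of $B$, and let $u,w$ be sections of $E\otimes\C$ such that
\[ b\cdot w=0,\qquad b\cdot u=\theta(\rho(b))\,u\qquad\text{for all sections $b$ of $B$.}\]
If $u(x)=w(x)$, then $u(x)=0$.
\end{thm}

Intuitively, $u$ and $w$ are weight vectors whose weights coincide when $t=0$, and the theorem says that the vectors themselves cannot coincide there.

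The proof has parallels with the approach of Crainic, Mestre and Struchiner \cite{CMS} to the deformations of Lie groupoids. In their work, infinitesimal automorphisms modulo inner ones form a deformation cohomology group, and this group depends only on the transverse geometry. A transverse symmetry lifts to an actual one when a curvature class of degree two vanishes, and compactness makes that class vanish. They combine this with Moser's argument to prove rigidity. We also use deformation cohomology, but to prove non-existence. The holonomy along the torus produces an outer derivation of the isotropy of $B$, defined for $t\neq0$, which distinguishes $u$ from $w$. Its curvature has two components, of which one vanishes by a Moser argument and the other by a cohomology vanishing on the torus. The derivation then extends over $t=0$.

Two ideas are borrowed from other work. Extracting a semisimple derivation from an algebraic hull is classical, and combining it with a vanishing statement is in the spirit of Carles' theorem that rigid Lie algebras are algebraic \cite{Ca}. The formulas for our foliations are modelled on Magnus' representation of the free metabelian group \cite{Ma}.

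\section{Examples}

In this section we prove Proposition \ref{prop-flex} and construct the foliations that will serve as counterexamples.

\subsection{Conventions}
Lie algebroids are smooth, real and of finite rank. Leaves and orbits are initial submanifolds. Hence the orbits of $A$ are contained in (respectively, equal to) the leaves of $\F$ precisely when $\rho(A_p)\subset F_p$ (respectively, $\rho(A_p)=F_p$) for all $p$.

If the anchor of $A$ is tangent to a submanifold $Z$, then $A|_Z$ is a Lie algebroid. It has a representation on the conormal bundle of $Z$, given by
\begin{equation}\label{eq-conormal}
a\cdot df=d(\rho(a)f)\qquad (f|_Z=0).
\end{equation}
An involutive module of holomorphic vector fields, with generators $X_k$, is regarded as the real singular foliation generated by the real vector fields underlying $X_k$ and $iX_k$.

\subsection{Foliations with two kinds of leaves}

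\begin{proof}[Proof of Proposition \ref{prop-flex}]
Let $M\subset\R^m$ be the domain and let $M'\subset M$ be the open set where $F_p\neq 0$. There $F$ is a regular foliation. Using the Bott connection, form the Lie algebroid $F\ltimes(TM'/F)$. As a vector bundle it is isomorphic to $TM'$, so it has a frame $e_1,\dots,e_m$, with $[e_i,e_j]=\sum c_{ij}^ke_k$.

Take a partition of unity $\{\chi_l\}$ on $M'$ with compact supports. Choose $\epsilon_l>0$ so small that the series $\sum_l\epsilon_l\chi_lc_{ij}^k$, $\sum_l\epsilon_l\chi_l\rho(e_i)$ and $\sum_l\epsilon_l\rho(e_i)(\chi_l)$ converge on $M$ with all derivatives. Put $\phi=\sum\epsilon_l\chi_l$ and $e_i'=\phi e_i$. Then
\[ [e_i',e_j']=\sum_k\phi c_{ij}^k\,e_k'+\rho(e_i)(\phi)\,e_j'-\rho(e_j)(\phi)\,e_i'.\]
In this frame, the anchor and the structure functions extend smoothly to $M$ and vanish to infinite order outside $M'$. They define the desired Lie algebroid.
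\end{proof}

\subsection{The foliation associated to a flat bundle}\label{sub-fol}
The following construction works with $\mathbb{K}=\R$ and real analytic data, or with $\mathbb{K}=\C$ and algebraic data over a smooth affine variety. Let $(W,\nabla)$ be a flat $\mathbb{K}$-vector bundle over $L$, and let $\alpha\in\Omega^1(L;W^*)$ be closed. Let $M$ be the total space of $W\oplus W^*\oplus\mathbb{K}$, with points $(t,y,w)$, and put
\[ u=w+\langle t,y\rangle,\qquad \theta=\langle t,\alpha\rangle .\]
Denote by $X^h$ the horizontal lift to $M$ of a vector field $X$ on $L$. For a section $\xi$ of $W^*$, denote by $\partial_\xi$ the vector field that translates $y$ by $\xi$. Thus $X^hu=0$ and $\partial_\xi u=\langle t,\xi\rangle$. We define $\F_\alpha$ to be the module generated by the vector fields
\[ \widetilde X=X^h+u\,\partial_{\alpha(X)},\qquad Y_{\xi,\eta}=u\big(\langle t,\xi\rangle\partial_\eta-\langle t,\eta\rangle\partial_\xi\big).\]

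\begin{lemma}\label{lem-fol}
$\F_\alpha$ is a singular foliation. The forms $dw$ and $du-u\theta$ vanish on its leaves. Along the submanifold $W=\{y=0,\ w=0\}$, its tangent distribution is the horizontal distribution of $W$.
\end{lemma}

\begin{proof}
All the generators kill $w$, and we have $\widetilde Xu=\theta(\widetilde X)u$ and $Y_{\xi,\eta}u=0$. Moreover $[X^h,\partial_\xi]=\partial_{\nabla_X\xi}$ and $[u\partial_\xi,u\partial_\eta]=Y_{\xi,\eta}$. Since $\nabla$ is flat and $\alpha$ is closed, it follows that
\begin{align*}
[\widetilde X,\widetilde X']&=\widetilde{[X,X']}+Y_{\alpha(X),\alpha(X')},\\
[\widetilde X,Y_{\xi,\eta}]&=Y_{\nabla_X\xi,\eta}+Y_{\xi,\nabla_X\eta}+\langle t,\alpha(X)\rangle Y_{\xi,\eta},
\end{align*}
and that the $Y$'s commute. The last assertion holds because $u=0$ on $W$.
\end{proof}

In a flat trivialization, with $\alpha=d\sigma$, the generic leaves are locally the level sets of $t$, $w$ and $ue^{-\langle t,\sigma\rangle}$. The zero section $L$ is a leaf, and along it one has $du=dw$.

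\section{The deformation complex along a leaf}

In this section and the next two we prove Theorem \ref{thm-weights}, and we keep its notation. We argue by contradiction, so we assume $u(x)=w(x)\neq0$. Replacing $B$ by the semidirect product $B\ltimes E$, we may also assume that $u$ and $w$ are sections of $\ker(\rho)\otimes\C$ with
\begin{equation}\label{eq-uw}
[b,w]=0,\qquad [b,u]=\theta(\rho(b))\,u .
\end{equation}

\subsection{The formal neighbourhood of the leaf}
Let $R=\C[[t_1,\dots,t_n]]$ be the ring of formal functions on $V_x$, with maximal ideal $\fm$ and field of fractions $K$. The group $\Gamma$ acts on $R$ by linear substitutions, and $\Lambda$ acts trivially.

Let $\mathcal B$ be the sheaf on $L$ of Taylor series, along the zero section, of sections of $B\otimes\C$. Let $\mathcal I\subset\mathcal B$ be the kernel of the anchor. Restricting $\mathcal I$ to the fibre $V_x$ gives a Lie algebra $\fa$ over $R$. Since $\ker(\rho)$ is a vector bundle, \emph{$\fa$ is a free $R$-module of finite rank}.

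Over a small coordinate box $O\subset L$, trivialize $V$ by parallel sections. Then $B$ becomes a family of transitive Lie algebroids over $O$, smoothly parametrized by small $t$. Choose a section $b$ whose anchor is the first coordinate field. The flow of $[b,\cdot]$ identifies $B$ with the product of the tangent bundle of an interval and a family of the same kind over a slice of $O$. We repeat this with the other coordinates, as in the usual splitting theorem \cite{Fe}. In the end $\mathcal B|_O$ is identified with the sheaf of pairs $(X,f)$, with anchor $X$ and bracket
\begin{equation}\label{eq-triv}
[(X,f),(X',f')]=\big([X,X'],\ Xf'-X'f+[f,f']\big).
\end{equation}
Here $X$ is a power series in $t$ of complex vector fields on $O$, and $f$ is a function from $O$ to a fixed copy of $\fa$, with smooth Taylor coefficients.

\subsection{Degrees $0$ and $1$}
The deformation cohomology of a transitive Lie algebroid is its cohomology with coefficients in the isotropy bundle \cite{CM}. We only need the beginning of that complex.

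\begin{dfn}
Let $\mathcal C^0=\mathcal I$. Let $\mathcal C^1$ be the sheaf of maps $\mathcal B\to\mathcal I$ that are linear over functions and are derivations of the bracket. The \emph{deformation complex along $L$} is $\ad:\mathcal C^0\to\mathcal C^1$.
\end{dfn}

We denote by $\fz$ the center of $\fa$, and by $\fo$ the quotient of the $R$-linear derivations by the inner ones. These are finitely generated $R$-modules, and they fit in an exact sequence
\begin{equation}\label{eq-four}
0\rmap\fz\rmap\fa\stackrel{\ad}{\rmap}\Der(\fa)\rmap\fo\rmap0 .
\end{equation}
The next lemma is the instance of Morita invariance \cite{CMS,SV} that we will use.

\begin{lemma}[Morita invariance]\label{lem-morita}
The cohomology sheaves of $\mathcal C^\bullet$ are locally constant, and evaluation at $x$ is a quasi-isomorphism from the stalk $\mathcal C^\bullet_x$ to $\fa\to\Der(\fa)$. The resulting action of any $\gamma\in\Gamma$ on $\fz\oplus\fo$ is induced by an automorphism $g_\gamma$ of $\fa$, which is semilinear over the action of $\gamma$ on $R$.
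\end{lemma}

\begin{proof}
In the model (\ref{eq-triv}), an element of $\mathcal C^1(O)$ has the form $(X,f)\mapsto\beta(X)+\varphi f$, where $\varphi:O\to\Der(\fa)$ and $\beta\in\Omega^1(O;\fa)$ satisfy
\[ d\varphi=-\ad\beta,\qquad d\beta=0 .\]
The element $\ad(b)$ corresponds to $\varphi=\ad b$ and $\beta=-db$. Fix $s\in O$. By the Poincar\'e lemma, every element of $\mathcal C^1(O)$ is uniquely the sum of a constant derivation and an element $\ad(b)$ with $b(s)=0$. Hence evaluation at $s$ is a quasi-isomorphism. The same holds on all smaller boxes, which proves the first assertion.

Every class has a constant representative. Therefore parallel transport inside $O$ is induced by the identification of the isotropy algebras that the trivialization provides. Composing these identifications along a loop gives $g_\gamma$.
\end{proof}

By (\ref{eq-uw}), the restrictions of $u$ and $w$ to $V_x$ define elements of $\fz$, which we denote by the same letters. In the model (\ref{eq-triv}) we have $dw=0$ and $du=\theta u$. Thus $w$ and $e^{-\int\theta}u$ are locally constant, and so
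\begin{equation}\label{eq-mon}
\gamma w=w,\qquad \gamma u=e^{\ell_\gamma}u\qquad(\gamma\in\Gamma).
\end{equation}
Here $\ell_\gamma$ is the linear form in $t$ given, up to sign, by the period of $\alpha$ along $\gamma$. By (A2), $\ell_\lambda\neq0$ for some $\lambda\in\Lambda$.

\subsection{The curvature}
For an $R$-module $Q$ we write $Q_K=Q\otimes_RK$, $Q_{(i)}=Q[1/t_i]$, $Q_{(ij)}=Q[1/t_it_j]$, and so on. We denote by $\check H^\bullet(Q)$ the cohomology of the \v{C}ech complex of the punctured formal neighbourhood,
\[ \check C^\bullet(Q):\qquad \bigoplus_iQ_{(i)}\rmap\bigoplus_{i<j}Q_{(ij)}\rmap\bigoplus_{i<j<k}Q_{(ijk)}\rmap\cdots .\]
Since $t_1,\dots,t_n$ is a regular sequence of length at least three, one has the Hartogs property
\begin{equation}\label{eq-hartogs}
\check H^0(Q)=Q,\qquad \check H^1(Q)=0\qquad\text{for $Q$ free.}
\end{equation}

The sequence (\ref{eq-four}) induces a \emph{curvature map}
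\[ \kappa:\check H^0(\fo)\rmap\check H^2(\fz).\]
Explicitly, one lifts $o\in\check H^0(\fo)$ to derivations $D_i\in\Der(\fa)_{(i)}$ and writes $D_j-D_i=\ad c_{ij}$ with $c_{ij}\in\fa_{(ij)}$. Then $\kappa(o)$ is the class of $c_{jk}-c_{ik}+c_{ij}$.

\begin{lemma}\label{lem-extend}
If $\kappa(o)=0$, then $o$ is represented by an element of $\Der(\fa)$.
\end{lemma}

\begin{proof}
After adding central elements to the $c_{ij}$, we may assume that they form a cocycle. By (\ref{eq-hartogs}) applied to $\fa$, we have $c_{ij}=b_j-b_i$ with $b_i\in\fa_{(i)}$. Then $D_i-\ad b_i$ does not depend on $i$. By (\ref{eq-hartogs}) applied to $\End(\fa)$, it is defined over $R$.
\end{proof}

The definition of $\kappa$ involves only $\fa$. The existence of a Lie algebroid over the whole torus constrains it as follows.

\begin{lemma}[Vanishing over the torus]\label{lem-torus}
Let $Q$ be a finitely generated $R$-module with an $R$-linear action of $\Lambda$. Assume that the module of coinvariants $Q/\sum_{\lambda}(\lambda-1)Q$ is killed by a power of $\fm$. Let $p:\fz\to Q$ be $R$-linear and $\Lambda$-equivariant. Then $p_*\kappa(o)=0$ for every $\Lambda$-invariant $o\in\check H^0(\fo)$.
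\end{lemma}

\begin{proof}
Since $j^*V$ is trivial as a flat bundle, the inverse images $j^{-1}\mathcal C^i$ are sheaves of $R$-modules on $\T$. By Lemma \ref{lem-morita} they fit in an exact sequence
\[ 0\rmap\underline\fz\rmap j^{-1}\mathcal C^0\rmap j^{-1}\mathcal C^1\rmap\underline\fo\rmap0,\]
where underlining denotes the associated local system. Tensor this with $\check C^\bullet(R)$, which is a bounded complex of flat modules. The two connecting homomorphisms in hypercohomology compose to a map
\[ \widetilde\kappa:\ \check H^0(\fo)^\Lambda=\mathbb H^0\big(\T,\check C^\bullet(\underline\fo)\big)\rmap\mathbb H^2\big(\T,\check C^\bullet(\underline\fz)\big).\]
Evaluation at $x$ maps the stalk of our sequence at $0\in\T$ to the sequence (\ref{eq-four}), and is the identity at both ends. Hence $\kappa(o)$ is, up to sign, the restriction of $\widetilde\kappa(o)$ to that stalk. Thus $p_*\kappa(o)$ is the restriction of a class in $\mathbb H^2(\T,\check C^\bullet(\underline Q))$.

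We claim that this group is zero. It suffices to show that $H^\bullet(\T,\underline{Q}{}')=H^\bullet(\pi_1\T,Q')$ vanishes for each $Q'=Q\otimes_RR'$, where $R'$ is one of the rings $R_{(i_0\dots i_k)}$. Let $I$ be the augmentation ideal of the commutative ring $R'[\pi_1\T]$. By hypothesis $IQ'=Q'$. By Nakayama's lemma, some element of $1+I$ kills $Q'$. Since $I$ acts as zero on group cohomology, this element acts on $H^\bullet(\pi_1\T,Q')$ both as zero and as the identity.
\end{proof}

\section{Holonomy and outer derivations}

We now construct the class to which the previous two lemmas will be applied.

\subsection{Invariant ideals}
Condition (A1) ensures that anything invariant is non-singular away from the origin.

\begin{lemma}\label{lem-ideal}
Every non-zero $\Gamma$-invariant ideal $J\subset R$ contains a power of $\fm$. Consequently, a finitely generated torsion $R$-module with a semilinear action of $\Gamma$ is killed by a power of $\fm$.
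\end{lemma}

\begin{proof}
The lowest order terms of the elements of $J$ span a non-zero invariant homogeneous ideal of $\C[t]$. Its zero set is a proper subset of $V_x\otimes\C$, stable under the Zariski closure of $\Gamma$. By (A1) it is contained in $\{0\}$. Hence $\fm^k\subset J+\fm^{k+1}$ for some $k$, and Nakayama's lemma gives $\fm^k\subset J$. For the second assertion, take $J$ to be the annihilator.
\end{proof}

Applying this to the torsion submodule of $\fo$, we see that $\fo_{(i)}$ and $\fo_{(ij)}$ embed in $\fo_K$.

\subsection{The semisimple part of the holonomy}

\begin{prop}\label{prop-D}
There exist a derivation $D$ of $\fa_K$, diagonalizable with rational eigenvalues, and a $K$-subspace $\fn\subset\ad(\fa_K)$, such that:
\begin{enumerate}
\item[(i)] $Du=u$ and $Dw=0$;
\item[(ii)] all the elements of $D+\fn$ have the same characteristic polynomial;
\item[(iii)] $D+\fn$ is stable under conjugation by every $g_\gamma$;
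\item[(iv)] $D\fz_K\subset\sum_{\lambda\in\Lambda}(\lambda-1)\fz_K$.
\end{enumerate}
\end{prop}

\begin{proof}
The linear algebraic $K$-group $\Aut(\fa_K)$ acts on $\fz_K\oplus\fo_K$. Let $C$ be the Zariski closure of the image of $\Lambda$ in $GL(\fz_K\oplus\fo_K)$. Let $H\subset\Aut(\fa_K)$ be the preimage of $C$, and let $\fh$ be its Lie algebra. Note that $g_\lambda\in H(K)$ for $\lambda\in\Lambda$. Since $C$ is commutative, $[\fh,\fh]$ acts trivially on $\fo_K$. In particular,
\begin{equation}\label{eq-hhh}
[\fh,[\fh,\fh]]\subset\ad(\fa_K).
\end{equation}
By (\ref{eq-mon}), $H$ fixes $w$ and acts on $u$ through a character $\chi$. This character has infinite order, because some $\ell_\lambda$ is non-zero.

Write the radical of $H$ as $S\ltimes U$, where $U$ is the unipotent radical and $S$ is a maximal torus of the radical defined over $K$. Such tori exist, and any two are conjugate under $U(K)$ \cite[18.2 and 19.2]{Bo}. Unipotent and semisimple groups have no non-trivial characters, so $\chi$ is non-trivial on $S$.

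The elements of $\Lie(S)\otimes\overline K$ with rational eigenvalues form the $\Q$-vector space spanned by the cocharacters of $S$. On this space, $\operatorname{tr}(D^2)$ is a positive definite rational quadratic form, and $d\chi$ is a non-zero rational linear form. Let $D$ be the unique element that minimizes $\operatorname{tr}(D^2)$ subject to $d\chi(D)=1$. By uniqueness it is Galois invariant, hence defined over $K$. Put
\[ \fn=\Lie(U)\cap\ad(\fa_K).\]

Property (i) is clear. Property (ii) holds because, over $\overline K$, the radical is triangular and $\Lie(U)$ is strictly triangular. Property (iv) holds because $H$ acts trivially on the $\Lambda$-coinvariants of $\fz_K$.

We turn to (iii). Conjugation by $g_\gamma$ preserves $H$, since $\Lambda$ is normal. It therefore preserves $U$ and $\fn$, and by (\ref{eq-mon}) it preserves $\chi$. It sends $S$ to a torus $e^ySe^{-y}$ with $y\in\Lie(U)$. The minimizing property of $D$ then gives
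\[ g_\gamma Dg_\gamma^{-1}=e^yDe^{-y}=D+[y,D]+\tfrac12[y,[y,D]]+\cdots .\]
All the terms after the first lie in $\Lie(U)$. Since $D$ is semisimple, $[y,D]\in[D,[D,\fh]]$, so $[y,D]$ is inner by (\ref{eq-hhh}). The inner derivations form an ideal, so the subsequent terms are inner as well.
\end{proof}

\begin{crl}\label{crl-o}
For each $i$ there exists $\delta_i\in(D+\fn)\cap\Der(\fa)_{(i)}$. In particular, the class of $D$ in $\fo_K$ defines a $\Lambda$-invariant element $o\in\check H^0(\fo)$.
\end{crl}

\begin{proof}
The elements $r\in R$ for which $rD+\fn$ meets $\Der(\fa)$ form a non-zero ideal. It is $\Gamma$-invariant by (iii), so it contains a power of each $t_i$ by Lemma \ref{lem-ideal}. This gives $\delta_i$. The classes of the $\delta_i$ agree in $\fo_K$, hence in $\fo_{(ij)}$. Invariance follows from (iii).
\end{proof}

\section{Moser's argument and the vanishing of the curvature}

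In this section we show that $\kappa(o)=0$ and conclude the proof of Theorem \ref{thm-weights}.

\subsection{Families with constant spectrum}
Along a family of inner derivations with constant eigenvalues, the variation of the semisimple part is again inner. We need an explicit primitive for this variation, and we need it to be independent of the path.

\begin{lemma}[Moser's argument]\label{lem-moser}
Let $\mathfrak L$ be a complex Lie algebra, possibly of infinite dimension, and let $a:\C^m\to\mathfrak L$ be an affine map. Assume that a non-zero polynomial $q\in\C[z]$ satisfies $q(\ad a(\tau))=0$ for all $\tau$. Then there is $P\in\C[z]$ with $P(0)=0$ such that:
\begin{enumerate}
\item[(i)] $\Delta(\tau):=\ad a(\tau)\circ P(\ad a(\tau))$ is the semisimple part of $\ad a(\tau)$;
\item[(ii)] the polynomial $1$-form $\Theta=P(\ad a)\,da$ satisfies $d\Theta=0$ and $d\Delta=\ad\Theta$.
\end{enumerate}
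\end{lemma}

\begin{proof}
Choose $P$ such that $zP(z)\equiv\mu$ modulo $(z-\mu)^e$ whenever $\mu$ is a root of $z^2q(z)$ of multiplicity $e$. Then $P(0)=0$, and $zP(z)$ computes the semisimple part of every operator killed by $zq(z)$. This gives (i).

Let $\Omega$ be the algebra of polynomial forms on $\C^m$. Adjoin to the graded Lie algebra $\Omega\otimes\mathfrak L$ an element $\mathbf d$ of degree one, with $[\mathbf d,\xi]=d\xi$ and $[\mathbf d,\mathbf d]=0$. On the enlarged algebra, the derivation $\ad a$ is killed by $zq(z)$. Its generalized eigenspaces therefore form a grading, and its semisimple part $\Delta=P(\ad a)\circ\ad a$ is again a derivation. We have
\[ \Delta\mathbf d=P(\ad a)[a,\mathbf d]=-\Theta .\]
Applying $\Delta$ to $[\mathbf d,\mathbf d]=0$ gives $d\Theta=0$. Applying it to $[\mathbf d,\xi]=0$, for constant $\xi\in\mathfrak L$, gives $d(\Delta\xi)=[\Theta,\xi]$.
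\end{proof}

\subsection{The two components of the curvature}
Inner derivations vanish on the center. So, by Proposition \ref{prop-D}(iii), the restriction of $D$ to $\fz_K$ commutes with $\Gamma$. We obtain two $\Gamma$-invariant submodules
\[ \fz'=\fz\cap\ker D,\qquad \fz''=\fz\cap D\fz_K .\]
Since $D$ is diagonalizable, their sum is direct and $\fz/(\fz'\oplus\fz'')$ is a torsion module. By Lemma \ref{lem-ideal}, this quotient vanishes after inverting any $t_i$. Hence
\begin{equation}\label{eq-split}
\check H^2(\fz)=\check H^2(\fz')\oplus\check H^2(\fz''),\qquad \check H^2(\fz'')\stackrel{\sim}{\rmap}\check H^2(\fz/\fz').
\end{equation}

\begin{prop}\label{prop-vanish}
The class $o$ of Corollary \ref{crl-o} satisfies $\kappa(o)=0$.
\end{prop}

\begin{proof}
We first show that $\kappa(o)$ lies in $\check H^2(\fz'')$. Write $\delta_i=D+\ad x_i$ with $x_i\in\fa_K$. In the complex Lie algebra $\mathfrak L=\C D\ltimes\fa_K$, consider the family
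\[ a(\tau)=D+\tau_1x_1+\dots+\tau_nx_n .\]
The operator $\ad a(\tau)$ maps $\mathfrak L$ into $\fa_K$, where it acts as an element of $D+\fn$. Hence Lemma \ref{lem-moser} applies, with $q$ equal to $z$ times the characteristic polynomial of $D$.

Let $c:\C^n\to\fa_K$ be the polynomial primitive of $\Theta$ with $c(0)=0$, and let $c_i$ be its value at the $i$-th basis vector. Integrating $d\Delta=\ad\Theta$ gives
\[ D_i:=\delta_iP(\delta_i)=D+\ad c_i .\]
Thus $D_i\in\Der(\fa)_{(i)}$ is a lift of $o$. Integrating $\Theta$ along the segment between two basis vectors gives
\[ c_j-c_i=P_{ij}(x_j-x_i),\qquad\text{where}\quad P_{ij}=\int_0^1P\big((1-s)\delta_i+s\delta_j\big)\,ds\ \in\End(\fa)_{(ij)} .\]
Since $\delta_i$ and $\delta_j$ have the same class in $\fo_{(ij)}$, we can write $x_j-x_i=b_{ij}+z_{ij}$, with $b_{ij}\in\fa_{(ij)}$ and $z_{ij}\in\fz_K$. On $\fz_K$, both $\delta_i$ and $\delta_j$ act as $D$. Therefore the element $c_{ij}:=P_{ij}b_{ij}$ of $\fa_{(ij)}$ satisfies
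\[ c_{ij}=c_j-c_i-P(D)z_{ij}.\]
It follows that $\ad c_{ij}=D_j-D_i$. Moreover, since $P(0)=0$,
\[ c_{jk}-c_{ik}+c_{ij}\in\fa_{(ijk)}\cap D\fz_K=\fz''_{(ijk)} .\]
So $\kappa(o)\in\check H^2(\fz'')$.

By (\ref{eq-split}), it remains to show that the image of $\kappa(o)$ in $\check H^2(Q)$ vanishes, where $Q=\fz/\fz'$. We have $\fz_K=\fz'_K\oplus D\fz_K$, so Proposition \ref{prop-D}(iv) shows that the $\Lambda$-coinvariants of $Q$ form a torsion module. As $\Lambda$ is normal, $\Gamma$ acts semilinearly on this module. By Lemma \ref{lem-ideal} it is killed by a power of $\fm$, and Lemma \ref{lem-torus} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-weights}]
By Proposition \ref{prop-vanish} and Lemma \ref{lem-extend}, some $\widetilde D\in\Der(\fa)$ differs from $D$ by an inner derivation of $\fa_K$. Since $u$ and $w$ are central, $\widetilde Du=u$ and $\widetilde Dw=0$. The equality $u(x)=w(x)$ means that $u-w\in\fm\fa$. As $\widetilde D$ is $R$-linear,
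\[ u=\widetilde D(u-w)\in\fm\fa ,\]
which contradicts $u(x)\neq0$.
\end{proof}

\section{Applications to the orbit problem}

We return to the foliations $\F_\alpha$ of Subsection \ref{sub-fol}. Both counterexamples will follow from the next criterion, which refers only to the tangent spaces of the leaves.

\begin{prop}\label{prop-crit}
Let $L_0\subset L$ be open, and let $V\subset W|_{L_0}$ be a flat real subbundle such that $(L_0,V,\alpha|_V)$ is admissible. Then no Lie algebroid $A$ over a neighbourhood of $L_0$ in $M$ satisfies both
\[ \rho(A_p)\subset F_p\ \text{ for all } p\qquad\text{and}\qquad \rho(A_p)=T_pL\ \text{ for all } p\in L_0 .\]
\end{prop}

\begin{proof}
Suppose that $A$ exists. By Lemma \ref{lem-fol}, along the submanifold $V\subset W\subset M$ the anchor takes values in the horizontal distribution, which is tangent to $V$. Hence $B=A|_V$ is a Lie algebroid. Its anchor maps onto the horizontal distribution along $L_0$, and therefore also near $L_0$.

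Let $E$ be the conormal bundle of $V$ in $M$. The functions $u$ and $w$ vanish on $V$, so $du$ and $dw$ are sections of $E\otimes\C$. By Lemma \ref{lem-fol}, every section $a$ of $A$ satisfies $\rho(a)w=0$ and $\rho(a)u=\theta(\rho(a))u$. By (\ref{eq-conormal}),
\[ a\cdot dw=0,\qquad a\cdot du=\theta(\rho(a))\,du .\]
But $u-w=\langle t,y\rangle$ vanishes to second order along $L$, so $du=dw\neq0$ there. This contradicts Theorem \ref{thm-weights}.
\end{proof}

\subsection{A compact leaf}

\begin{proof}[Proof of Theorem \ref{thm-leaf}]
Let $\Sigma$ be a closed real analytic surface whose fundamental group surjects onto $SL_3(\Z)$. Consider the flat torus bundle
\[ L=\widetilde\Sigma\times_{\pi_1(\Sigma)}(\R^3/\Z^3).\]
Let $W^*$ be the flat bundle over $L$ associated to the standard representation of $SL_3(\Z)$. The form $(ds_1,ds_2,ds_3)$ on $\R^3/\Z^3$ induces a closed form $\alpha\in\Omega^1(L;W^*)$.

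The triple $(L,W,\alpha)$ is admissible. Indeed, $SL_3(\Z)$ is Zariski dense in $SL_3(\C)$, and for $j$ we can take the inclusion of a fibre. The manifold $M$ has dimension $5+3+3+1=12$, and Proposition \ref{prop-crit} gives the first assertion.

On a fibre of $M\to L$, the foliation $\F_\alpha$ induces the foliation generated by three commuting fields $Y_{\xi,\eta}$. The splitting theorem for singular foliations \cite{AS,AZ} now gives the second assertion.
\end{proof}

\begin{rmk}
The condition $n\geq3$ cannot be dropped. If $W$ has rank two, then the map $TL\oplus\wedge^2W^*\to TM$ defined by our generators is injective on a dense open set, so $\F_\alpha$ is itself the module of sections of a Lie algebroid. In particular, the same construction with $SL_2(\Z)$ shows that Theorem \ref{thm-weights} fails for $n=2$.
\end{rmk}

\subsection{An algebraic leaf}
To obtain polynomial vector fields, we replace the torus bundle by a family of abelian surfaces. We use three standard results.
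\begin{enumerate}
\item[(a)] For large $m$, the universal principally polarized abelian surface with level $m$ structure is a smooth quasi-projective variety $\mathcal A$. It is aspherical, with fundamental group $\Gamma=\Gamma(m)\ltimes\Z^4$, where $\Gamma(m)\subset Sp_4(\Z)$ is the principal congruence subgroup (\cite[Theorem 7.9]{MFK}, \cite[Chapter 8]{BL}).
\item[(b)] Over any quasi-projective variety there is a torsor under a vector bundle whose total space is affine \cite[Lemme 1.5]{Jo}.
\item[(c)] On a smooth complex variety, taking horizontal sections is an equivalence from algebraic flat bundles with regular singularities to complex local systems \cite[Th\'eor\`eme II.5.9]{De}.
\end{enumerate}

\begin{lemma}\label{lem-alg}
There exist a smooth complex affine variety $L$, an algebraic flat bundle $W$ over it, and a closed algebraic form $\alpha\in\Omega^1(L;W^*)$, for which the hypothesis of Proposition \ref{prop-crit} holds with $L_0$ relatively compact.
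\end{lemma}

\begin{proof}
Let $L\to\mathcal A$ be given by (a) and (b). It is a homotopy equivalence. The affine action of $\Gamma$ on $\R^4$ defines an extension of representations
\[ 0\rmap\R^4\rmap\R^5\rmap\R\rmap0,\]
which does not split over $\Lambda=\Z^4$. Complexifying and applying (c), we get an exact sequence of algebraic flat bundles
\[ 0\rmap W^*\rmap\mathcal E\rmap\mathcal O_L\rmap0 .\]
As $L$ is affine, the section $1$ lifts to an algebraic section $e$ of $\mathcal E$. Then $\alpha=\nabla e$ is a closed $W^*$-valued form representing the class of the extension. Let $V\subset W$ be the flat real subbundle corresponding to the dual of $\R^4$. It need not be algebraic.

Embed $L$ as a closed subvariety of an affine space. The squared norm is a proper real polynomial function on $L$, so it has finitely many critical values. Hence, if $L_0$ is the intersection of $L$ with a large open ball, the inclusion $L_0\subset L$ is a homotopy equivalence.

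Condition (A1) holds because $\Gamma(m)$ is Zariski dense in $Sp_4(\C)$, which is transitive on $\C^4\setminus\{0\}$. Since $L_0$ is aspherical, the inclusion of $\Lambda$ is induced by a smooth map $j:\R^4/\Z^4\to L_0$. The form $j^*\alpha$ is not exact, because the extension does not split over $\Lambda$. This gives (A2).
\end{proof}

\subsection{Shrinking the leaf to a point}

\begin{proof}[Proof of Theorem \ref{thm-poly}]
Let $(M,\F_\alpha)$ be associated to the data of Lemma \ref{lem-alg}. Then $M$ is a smooth affine variety, which we embed as a closed subvariety of some $\C^{N-1}$. The map
\[ \iota:M\times\C^*\rmap\C^{N-1}\times\C^*,\qquad \iota(p,\epsilon)=(\epsilon p,\epsilon)\]
is a closed embedding. Let $\F$ be the module of polynomial vector fields on $\C^N$ that are tangent to the image of $\iota$ and whose restriction to it lies in $\F_\alpha\otimes\C[\epsilon,\epsilon^{-1}]$. This module is closed under the bracket, and it is finitely generated by Hilbert's basis theorem. So it defines a singular foliation.

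Any $X\in\F_\alpha$ extends to an algebraic vector field on $\C^{N-1}\times\C^*$. Hence, for large $k$, the field $\epsilon^kX$ is the restriction of an element of $\F$. It follows that, for each $\epsilon\neq0$, the submanifold $M_\epsilon=\iota(M\times\{\epsilon\})$ is a union of leaves of $\F$, and these leaves are those of $\F_\alpha$.

Suppose that, on some neighbourhood $\Omega$ of the origin, the leaves of $\F$ are the orbits of a Lie algebroid $A$. Since $L_0$ is relatively compact, $\iota(L_0\times\{\epsilon\})\subset\Omega$ for small $\epsilon\neq 0$. The restriction of $A$ to $M_\epsilon\cap\Omega$ then contradicts Proposition \ref{prop-crit}.
\end{proof}

\begin{rmk}
A Lie algebroid can be pulled back to any submanifold transverse to its orbits. Hence the pull-back of $\F$ by a submersion whose image contains the origin is again a counterexample. We have not tried to minimize $N$. Our argument uses Taylor series, so it does not decide whether the partition is \emph{homeomorphic} to a partition into orbits.
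\end{rmk}

\end{document}
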